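\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Ll}{\mathcal L}
\newcommand{\bth}{{\boldsymbol\theta}}
\newcommand{\pw}[1]{^{\langle #1\rangle}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Singular spectrum of bijective substitution shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every primitive bijective substitution of constant length has purely singular spectrum, in any dimension and whether or not its columns commute. This answers a question of Berlinkov and Solomyak and confirms a suggestion of Bartlett. It is a case of a criterion on the finite semigroup generated by the columns: the spectrum is singular as soon as two corner columns permute the minimal left ideals. In the bijective case our estimates are uniform, so they also apply to sequences of substitutions and to compact alphabets.
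\end{abstract}

\maketitle

\section{Introduction}

In this article we study the spectral type of constant length substitution shifts and of their $\Z^d$ analogues, the shifts of block substitutions. Such a substitution $\theta$ is a family of maps from an alphabet to itself, its \emph{columns}, indexed by the $|\ell|$ points of a rectangular block. It is \emph{bijective} if every column is a permutation. The continuous part of the spectrum can be singular, as for the Thue--Morse substitution, or Lebesgue, as for the Rudin--Shapiro substitution. The first of these is bijective and the second is not. We consider two questions.
\begin{enumerate}
\item Does every bijective substitution have singular spectrum?
\item For a bijective substitution, is the Lyapunov exponent $\chi(\theta)$ of the Fourier matrix cocycle always smaller than $\frac12\log|\ell|$?
\end{enumerate}
Berlinkov and Solomyak ask the first in \cite[Section 6.1, Question (i)]{BS}. Bartlett \cite{Bartlett} suggested a positive answer in all dimensions; see also \cite{Frank-survey}. The second was left open by Ma\~nibo \cite{Manibo}. The answers were known when the columns commute. We answer both questions in general.

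\begin{thm}\label{thm:bijective}
Let $\theta$ be a primitive bijective block substitution in dimension $d\geq1$. Then its shift has purely singular spectrum. Moreover, the maximal spectral type is carried by a set of Hausdorff dimension less than $d$, and $\chi(\theta)<\frac12\log|\ell|$.
\end{thm}

Our first tool is algebraic, and we take it from Bustos-Gajardo, Kellendonk and Yassawi \cite{BKY}. They read the factors of a substitution shift from the kernel of the semigroup $S_\theta$ generated by the columns. In particular, they identify the minimal left ideals of $S_\theta$, that is, the classes of Green's $\Ll$-relation in the kernel, with partitions of the alphabet. When there is only one such partition, it encodes $\theta$ onto a bijective substitution. We use all of these partitions at once. They define a Hilbert space, the \emph{kernel module}, on which the columns of any substitution act isometrically on average. The spectral type is then decided by whether certain matrix polynomials on this space can have constant norm along a coset of roots of unity. This leads to the following alternative, stated more precisely in Theorem \ref{thm:alternative}.

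\begin{thm}\label{thm:gap}
Let $\theta$ be a primitive block substitution in dimension $d$. Either its maximal spectral type dominates Lebesgue measure and $\chi(\theta)=\frac12\log|\ell|$, or its maximal spectral type is carried by a set of Hausdorff dimension less than $d$ and $\chi(\theta)<\frac12\log|\ell|$.
\end{thm}

Our second tool is a comparison of orders of vanishing at the origin, which excludes constant norm when the extreme coefficients of the polynomials are invertible. The semigroup acts on its minimal left ideals by right multiplication, and this action supplies the invertibility. We obtain a criterion which contains Theorem \ref{thm:bijective}.

\begin{thm}\label{thm:corners}
Let $\theta$ be a primitive block substitution. Suppose that the columns at two different corners of the block both permute the minimal left ideals of $S_\theta$. Then the conclusions of Theorem \ref{thm:bijective} hold.
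\end{thm}

For $d=1$ the hypothesis concerns the first and the last column. It holds if these two are permutations, whatever the others are, and it holds if $S_\theta$ has a unique minimal left ideal.

The argument with orders of vanishing does not require the same substitution to be used at each level. It therefore also proves the following.

\begin{thm}\label{thm:sequences}
Let a compact group $G$ act continuously on a compact metrisable alphabet $\Aa$. Let $\bth$ be any sequence of block substitutions in dimension $d$ whose columns belong to $G$ and whose side lengths are at most $L$. Then the shift $X_\bth$ has purely singular spectrum for every invariant probability measure. If $\Aa$ is finite, the maximal spectral type is carried by a set of Hausdorff dimension at most $d-\delta$, where $\delta>0$ depends only on $|\Aa|$, $L$ and $d$.
\end{thm}

We now discuss earlier work. Queff\'elec \cite{Queffelec} described the maximal spectral type of a constant length substitution and proved singularity for commutative bijective substitutions. Baake and Grimm \cite{BG} treated bijective block substitutions on two letters. Bartlett \cite{Bartlett} extended Queff\'elec's theory to $\Z^d$, including the commutative case, and gave an algorithm which decides singularity for any one substitution. He showed that the only bijective example believed to have a Lebesgue component is in fact singular, and he checked by computer the bijective substitutions of length at most five on at most five letters. Berlinkov and Solomyak \cite{BS} proved singularity for $d=1$ when the substitution matrix has no eigenvalue of modulus $\sqrt\ell$. This does not cover all bijective substitutions; see Example \ref{ex:quaternion}.

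The inequality $\chi(\theta)<\frac12\log|\ell|$ appears as a sufficient condition for singularity in the work of Baake, G\"ahler and Ma\~nibo \cite{BGM} and of Bufetov and Solomyak \cite{BuSo}. It is verified in \cite{BGM} for commutative bijective substitutions. Theorem \ref{thm:gap} shows that for block substitutions it is also necessary. The choice between singular spectrum and a Lebesgue component is already in \cite{Queffelec,Bartlett}; what we add is the criterion on the kernel module and the rate. Bijective substitutions on compact abelian groups were studied by Ma\~nibo, Rust and Walton \cite{MRW}.

Several ingredients of our proofs have a history. The form that we put on the kernel module is one of the positive eigenvectors of the coincidence matrix which Queff\'elec considers. Averaging over the fibres of $z\mapsto z^\ell$ is how Fouvry and Mauduit \cite{FM} estimate the $L^1$ norm of the Thue--Morse polynomials. The link between small $L^1$ norms and singular spectrum is familiar from Bourgain \cite{Bourgain} and Guenais \cite{Guenais}. Orders of vanishing are a standard device for Mahler equations \cite{Nishioka}.

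The article is organised as follows. In Section \ref{sec:prelim} we fix notation, reduce singularity to an $L^1$ estimate, and define flat vectors. In Section \ref{sec:semigroup} we construct the kernel module and prove Theorem \ref{thm:gap}. In Section \ref{sec:corners} we show that invertible corners exclude flat vectors, and deduce Theorems \ref{thm:corners}, \ref{thm:bijective} and \ref{thm:sequences}, in that order.

\section{Preliminaries}\label{sec:prelim}

\subsection{Block substitutions}
Fix $d\geq1$. A \emph{size} is a vector $\ell=(\ell_1,\dots,\ell_d)$ of integers $\ell_i\geq2$. We put
\[
[\ell]=\prod_i\{0,\dots,\ell_i-1\},\qquad |\ell|=\prod_i\ell_i ,
\]
and we multiply and divide integer vectors coordinatewise. A point $j\in[\ell]$ is a \emph{corner} if $j_i\in\{0,\ell_i-1\}$ for every $i$. Let $\T$ be the unit circle and $dz$ the Haar probability measure on $\T^d$. For $z\in\T^d$ we write
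\[
z^j=z_1^{j_1}\cdots z_d^{j_d},\qquad z\pw{\ell}=(z_1^{\ell_1},\dots,z_d^{\ell_d}).
\]
The letter $C$ denotes constants which do not depend on the level $n$ and may change from line to line.

A \emph{block substitution} $\theta$ of size $\ell$ on an alphabet $\Aa$ is a family of maps $\theta_j:\Aa\to\Aa$, $j\in[\ell]$, called its \emph{columns}. It replaces a letter $a$ by the pattern $\theta(a)=(\theta_j(a))_{j\in[\ell]}$. If $\theta'$ has size $\ell'$, then the composition $\theta\theta'$ has size $\ell\ell'$ and columns
\[
(\theta\theta')_{j+\ell j'}=\theta_j\circ\theta'_{j'}.
\]
We write $\theta^n_j$ for the columns of $\theta^n$.

Suppose that $\Aa$ is finite. The shift $X_\theta\subset\Aa^{\Z^d}$ consists of the configurations whose finite patterns all occur in patterns $\theta^n(a)$. We call $\theta$ \emph{primitive} if, for some $n$, every $\theta^n(a)$ contains every letter. In that case $X_\theta$ has a unique invariant probability measure, and the frequency of any pattern in $\theta^n(a)$ tends to the measure of its cylinder as $n\to\infty$; see \cite{Queffelec,Frank,Bartlett}. The spectrum of the shift is that of the Koopman representation for this measure. It is \emph{purely singular} if all spectral measures are singular with respect to $dz$.

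A map $g:\Aa\to\Aa$ acts linearly on $\C^\Aa$ by $g_*\delta_a=\delta_{g(a)}$, where $(\delta_a)$ is the standard basis. The \emph{Fourier matrices} of $\theta$ are
\[
M_n(z)=\sum_{j\in[\ell^n]}z^j\,(\theta^n_j)_* .
\]
They satisfy $M_{k+n}(z)=M_k(z)M_n(z\pw{\ell^k})$. By subadditivity the limit
\[
\chi(\theta)=\lim_{n\to\infty}\frac1n\int\log\|M_n(z)\|\,dz
\]
exists. Parseval's identity and Jensen's inequality give $\chi(\theta)\leq\frac12\log|\ell|$.

\subsection{Hierarchies and spectral measures}
In this subsection $\Aa$ is a compact metrisable space, and $\bth=(\theta^{(n)})_{n\geq1}$ is a sequence of block substitutions on $\Aa$ with continuous columns and with sizes $\ell^{(n)}$. Put $N_0=(1,\dots,1)$ and $N_n=\ell^{(1)}\cdots\ell^{(n)}$. For $k<n$ let $\Theta^{k,n}=\theta^{(k+1)}\cdots\theta^{(n)}$, a substitution of size $N_n/N_k$.

\begin{definition}
A \emph{hierarchy} is a sequence $\xi=(\Gamma_n,x^n)_{n\geq0}$, where $\Gamma_n$ is a coset of $N_n\Z^d$, $\Gamma_{n}\subset\Gamma_{n-1}$, and the maps $x^n:\Gamma_n\to\Aa$ satisfy
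\[
x^{n-1}(g+N_{n-1}j)=\theta^{(n)}_j(x^n(g))\qquad (n\geq 1,\ g\in\Gamma_n,\ j\in[\ell^{(n)}]).
\]
The hierarchies form a compact metrisable space $Y$, on which $\Z^d$ acts by translation. The shift $X_\bth$ is the image of $Y$ under $\xi\mapsto x^0$.
\end{definition}

A diagonal argument shows that $X_\bth$ contains every configuration whose finite patterns all occur in patterns $\Theta^{0,n}(a)$. In particular it contains $X_\theta$ when the sequence is constant. Working with hierarchies lets us avoid any assumption of recognisability.

Let $\mu$ be an invariant probability measure on $X_\bth$. Since $\Z^d$ is amenable, $\mu$ lifts to an invariant probability measure on $Y$. We fix a lift and regard $L^2(\mu)$ as a subspace of $L^2(Y)$. Let $U^jf(\xi)=f(\xi+j)$, where $\xi+j$ is $\xi$ translated by $j$. Write $U^j=\int z^j\,d\Pi(z)$ with $\Pi$ projection valued, so that the spectral measure of $f$ is $\sigma_f(E)=\|\Pi(E)f\|^2$.

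For $\phi\in C(\Aa)$, let $[\phi]_n$ be the function on $Y$ which equals $\phi(x^n(0))$ if $0\in\Gamma_n$, and $0$ otherwise. The $|N_n|$ possible cosets $\Gamma_n$ are equally likely, so
\begin{equation}\label{eq:norm}
\|[\phi]_n\|_2\leq\|\phi\|_\infty\,|N_n|^{-1/2}.
\end{equation}
If $0\in\Gamma_k$, there is exactly one $j\in[N_n/N_k]$ with $-N_kj\in\Gamma_n$. Hence
\begin{equation}\label{eq:refine}
[\phi]_k=\sum_{j\in[N_n/N_k]}U^{N_kj}\,[\phi\circ\Theta^{k,n}_j]_n .
\end{equation}

\begin{lem}\label{lem:generate}
The closed linear span of the functions $U^p[\phi]_k$, for $p\in\Z^d$, $k\geq0$ and $\phi\in C(\Aa)$, contains $L^2(\mu)$.
\end{lem}
\begin{proof}
It suffices to approximate a function $f$ of the form $f(x)=F(x|_R)$, with $R\subset\Z^d$ finite and containing $0$, and $F\in C(\Aa^R)$. For each $p$ with $p+R\subset[N_k]$ put $\phi_p(a)=F\big((\Theta^{0,k}_{p+r}(a))_{r\in R}\big)$. Then $\sum_pU^p[\phi_p]_k$ equals $f$ on the set where $-p\in\Gamma_k$ for one of these $p$, and vanishes elsewhere. The measure of that set tends to $1$ as $k\to\infty$.
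\end{proof}

\begin{lem}\label{lem:carrier}
Let $K\subset C(\Aa)$ be a finite dimensional space which is stable under composition with all the columns. Let $\phi\in K$, $k\geq0$ and $0<\eta\leq\frac12$. Suppose that
\begin{equation}\label{eq:L1}
\int\Big|\sum_{j\in[N_n/N_k]}z^j\,\phi(\Theta^{k,n}_j(a))\Big|\,dz\leq C|N_n|^{1/2-\eta}
\end{equation}
for all $n>k$ and $a\in\Aa$. Then the spectral measure $\sigma$ of $[\phi]_k$ is carried by a Borel set of Hausdorff dimension at most $d-\eta/2$.
\end{lem}
\begin{proof}
Choose points $a_1,\dots,a_q\in\Aa$ and a basis $e_1,\dots,e_q$ of $K$ such that $\psi=\sum_i\psi(a_i)e_i$ for all $\psi\in K$. By \eqref{eq:refine},
\[
[\phi]_k=\sum_{i=1}^qT_{n,i}(U)[e_i]_n,\qquad T_{n,i}(z)=\sum_jz^{N_kj}\phi(\Theta^{k,n}_j(a_i)).
\]
The polynomial $T_{n,i}$ has exponents in $[N_n]$, and its $L^1$ norm is the integral in \eqref{eq:L1} for $a=a_i$. Let $E_n$ be the set of $z$ with $\max_i|T_{n,i}(z)|>|N_n|^{1/2-\eta/2}$. By \eqref{eq:norm},
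\[
\sigma(\T^d\setminus E_n)^{1/2}\leq|N_n|^{1/2-\eta/2}\sum_i\|[e_i]_n\|_2\leq C|N_n|^{-\eta/2}.
\]
Since $|N_n|\geq2^n$, the Borel--Cantelli lemma shows that $\sigma$ is carried by $\limsup E_n$.

To bound the dimension of this set, give the circle length $1$ and cut $\T^d$ into $|N_n|$ boxes $Q$ whose sides are the reciprocals of the coordinates of $N_n$. Apply the inequality $\sup_I|g|\leq|I|^{-1}\int_I|g|+\int_I|g'|$ in each variable, and then Bernstein's inequality in $L^1$. This gives
\[
\sum_Q\sup_Q|T_{n,i}|\leq C|N_n|\,\|T_{n,i}\|_1 .
\]
Therefore $E_n$ meets at most $C|N_n|^{1-\eta/2}$ boxes. Let $r_n$ be the largest coordinate of $N_n$, so that $2^n\leq r_n\leq|N_n|$. Each box is covered by at most $2^dr_n^d/|N_n|$ cubes of side $1/r_n$. Hence $E_n$ is covered by at most $Cr_n^{d-\eta/2}$ such cubes. For $s>d-\eta/2$ the series $\sum_nr_n^{d-\eta/2-s}$ converges, so $\limsup E_n$ has zero $s$-dimensional Hausdorff measure.
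\end{proof}

\subsection{Symbols and flat vectors}
Let $V\neq0$ be a finite dimensional complex Hilbert space. A \emph{symbol} of size $\ell$ on $V$ is a polynomial $B(z)=\sum_{j\in[\ell]}z^jP_j$ whose coefficients are operators on $V$. It is \emph{normalised} if
\[
\sum_{j\in[\ell]}\|P_jx\|^2=|\ell|\,\|x\|^2\qquad\text{for all }x\in V.
\]
The product of $B$ with a symbol $B'$ of size $\ell'$ is
\[
(B*B')(z)=B(z)B'(z\pw\ell).
\]
This is a symbol of size $\ell\ell'$ whose coefficient at $j+\ell j'$ is $P_jP'_{j'}$. The product is associative, and a product of normalised symbols is normalised.

For $w\in\T^d$, the \emph{fibre} $\Omega_\ell(w)=\{z:z\pw\ell=w\}$ has $|\ell|$ points. The monomials $z^j$, $j\in[\ell]$, are orthonormal for the uniform probability on it. So for normalised $B$,
\begin{equation}\label{eq:parseval}
\frac1{|\ell|}\sum_{z\in\Omega_\ell(w)}\|B(z)x\|^2=|\ell|\,\|x\|^2 .
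\end{equation}

\begin{definition}
A nonzero vector $x$ is \emph{flat for $B$ over $w$} if $\|B(z)x\|$ is constant on $\Omega_\ell(w)$. We put
\[
\kappa(B,w)=\max_{\|x\|=1}\ |\ell|^{-3/2}\sum_{z\in\Omega_\ell(w)}\|B(z)x\|,\qquad\kappa(B)=\max_w\kappa(B,w).
\]
\end{definition}

For a fixed size, $\kappa(B,w)$ is continuous in $(B,w)$.

\begin{lem}\label{lem:kappa}
Let $B$ and $B'$ be normalised symbols on $V$, of sizes $\ell$ and $\ell'$.
\begin{enumerate}
\item We have $\kappa(B,w)\leq1$, with equality if and only if $B$ has a flat vector over $w$.
\item We have $\int\|B(z)x\|\,dz\leq\kappa(B)|\ell|^{1/2}\|x\|$ and $\kappa(B*B')\leq\kappa(B)\kappa(B')$.
\item If $\kappa(B,w')<1$ for some $w'\in\Omega_{\ell'}(w)$, then $\kappa(B*B',w)<1$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from \eqref{eq:parseval} and the Cauchy--Schwarz inequality, with its case of equality. Integrating over $w$ gives the first inequality of (2).

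The fibre $\Omega_{\ell\ell'}(w)$ is the disjoint union of the fibres $\Omega_\ell(w')$ with $w'\in\Omega_{\ell'}(w)$, and on $\Omega_\ell(w')$ we have $(B*B')(z)x=B(z)B'(w')x$. Summing first over $z$ and then over $w'$ gives the second inequality of (2).

Suppose that $x$ is flat for $B*B'$ over $w$. By \eqref{eq:parseval} the constant value of $\|(B*B')(z)x\|$ is positive. So for each $w'\in\Omega_{\ell'}(w)$ the vector $B'(w')x$ is nonzero, and it is flat for $B$ over $w'$. Together with (1), this proves (3).
\end{proof}

\section{The semigroup of a substitution and its spectral type}\label{sec:semigroup}

Throughout this section $\theta$ is a block substitution of size $\ell$ on a finite alphabet $\Aa$. Its Fourier matrix $M_1$ is a symbol, but it need not be normalised for the standard inner product. We use the minimal left ideals of $S_\theta$ to replace it by a normalised symbol.

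\subsection{Semigroup preliminaries}
Let $S_\theta$ be the semigroup generated by the columns of $\theta$ under composition. A map $f:\Aa\to\Aa$ defines the partition $\Pp_f$ of $\Aa$ into the nonempty sets $f^{-1}(a)$. We use the following facts about finite semigroups of maps, for which we refer to \cite[Section 3.1]{BKY}. The smallest two-sided ideal $\ker S_\theta$, called the \emph{kernel}, consists of the elements of minimal rank. It is the disjoint union of the minimal left ideals. Two of its elements $f,f'$ lie in the same minimal left ideal if and only if $\Pp_f=\Pp_{f'}$.

We may therefore identify the set of minimal left ideals with
\[
\Lambda=\{\Pp_f:f\in\ker S_\theta\}.
\]
All members of $\Lambda$ have the same number of blocks. Right multiplication of minimal left ideals by $g\in S_\theta$ becomes the action $\Pp_f\cdot g=\Pp_{fg}$.

\begin{lem}\label{lem:action}
For $\Pp\in\Lambda$ and $g\in S_\theta$, the map $A\mapsto g^{-1}(A)$ is a bijection from $\Pp$ to $\Pp\cdot g$. The action of $S_\theta$ on $\Lambda$ is transitive. If $g$ is a permutation of $\Aa$, then it permutes $\Lambda$.
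\end{lem}
\begin{proof}
Let $\Pp=\Pp_f$ with $f\in\ker S_\theta$. The blocks of $\Pp_{fg}$ are the nonempty sets $g^{-1}(A)$, $A\in\Pp$. As $fg$ has the same rank as $f$, none of these sets is empty. This proves the first claim, and the last follows from it. If $g\in\ker S_\theta$, then $\Pp_{fg}$ is coarser than $\Pp_g$ and has equally many blocks. So $\Pp\cdot g=\Pp_g$, which gives transitivity.
\end{proof}

\subsection{The kernel module}
Consider the Markov chain on $\Lambda$ which moves from $\Pp$ to $\Pp\cdot\theta_j$, with $j$ uniform in $[\ell]$. It is irreducible by Lemma \ref{lem:action}, so its stationary distribution $\nu$ is positive everywhere. For $x\in\C^\Aa$ and $A\subset\Aa$ write $x(A)=\sum_{a\in A}x_a$, and put
\[
\|x\|_\theta^2=\sum_{\Pp\in\Lambda}\nu(\Pp)\sum_{A\in\Pp}|x(A)|^2 .
\]
The null space of this seminorm is
\[
Z=\{x\in\C^\Aa: f_*x=0\text{ for all }f\in\ker S_\theta\}.
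\]
It is stable under every $g_*$, $g\in S_\theta$, because the kernel is an ideal. It does not contain any $\delta_a$.

\begin{definition}
The \emph{kernel module} of $\theta$ is the Hilbert space $V_\theta=\C^\Aa/Z$, with the norm $\|\cdot\|_\theta$. We denote by $B_n(z)$ the operator that $M_n(z)$ induces on $V_\theta$.
\end{definition}

Thus $B_n=B_1*\cdots*B_1$, with $n$ factors. If $\theta$ is bijective, then $\Lambda$ contains only the partition into singletons, $V_\theta$ is $\C^\Aa$ with its standard norm, and $B_n=M_n$.

\begin{prop}\label{prop:module}
The symbol $B_1$ is normalised. If $g\in S_\theta$ permutes $\Lambda$, then $g_*$ induces an invertible operator on $V_\theta$.
\end{prop}
\begin{proof}
We have $(g_*x)(A)=x(g^{-1}(A))$. By Lemma \ref{lem:action},
\begin{equation}\label{eq:push}
\|g_*x\|_\theta^2=\sum_{\Pp\in\Lambda}\nu(\Pp)\sum_{A\in\Pp\cdot g}|x(A)|^2 .
\end{equation}
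Averaging over $g=\theta_j$, $j\in[\ell]$, and using that $\nu$ is stationary, we get $\|x\|_\theta^2$. If $g$ permutes $\Lambda$, every member of $\Lambda$ occurs in \eqref{eq:push} with positive weight. Then $g_*x\in Z$ implies $x\in Z$.
\end{proof}

\subsection{Flat vectors and the spectral type}
The next result implies Theorem \ref{thm:gap}.

\begin{thm}\label{thm:alternative}
Let $\theta$ be primitive.
\begin{enumerate}
\item Suppose that $B_n$ has a flat vector over $w$ for every $n$ and every $w$. Then the maximal spectral type of $X_\theta$ dominates $dz$, and $\chi(\theta)=\frac12\log|\ell|$.
\item Otherwise there is $\eta\in(0,\frac12]$ such that
\begin{equation}\label{eq:saving}
\int\|M_n(z)\|\,dz\leq C|\ell|^{n(1/2-\eta)}\qquad\text{for all }n.
\end{equation}
In this case $\chi(\theta)\leq(\frac12-\eta)\log|\ell|$, and the maximal spectral type is carried by a set of Hausdorff dimension at most $d-\eta/2$.
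\end{enumerate}
\end{thm}
\begin{proof}
(1) Given $z$, take a unit vector $x$ which is flat for $B_n$ over $z\pw{\ell^n}$. By \eqref{eq:parseval}, $\|B_n(z)x\|_\theta=|\ell|^{n/2}$. Since $B_n(z)$ is induced by $M_n(z)$ on a fixed quotient space, there is $c>0$ such that
\[
\sum_{a,b\in\Aa}|M_n(z)_{b,a}|^2\geq c\,|\ell|^n\qquad\text{for all }n\text{ and }z.
\]
It follows that $\chi(\theta)=\frac12\log|\ell|$.

The entry $M_n(z)_{b,a}$ is the sum of $z^j$ over the positions $j$ of the letter $b$ in $\theta^n(a)$. So the Fourier coefficients of the measure $|\ell|^{-n}|M_n(z)_{b,a}|^2\,dz$ are the frequencies in $\theta^n(a)$ of two letters $b$ at a given displacement. Hence this measure converges weakly to the spectral measure $\sigma_b$ of the indicator function of $\{x_0=b\}$. In the limit we obtain $|\Aa|\sum_b\sigma_b\geq c\,dz$.

(2) By Lemma \ref{lem:kappa}(1) and continuity, there are $m$ and a nonempty open set $O\subset\T^d$ such that $\kappa(B_m,w)<1$ for $w\in O$. For large $m'$, every fibre $\Omega_{\ell^{m'}}(w)$ meets $O$. Then $\kappa(B_{m+m'})<1$ by Lemma \ref{lem:kappa}(3). By parts (1) and (2) of that lemma, there is $\eta_0\in(0,\frac12]$ with
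\begin{equation}\label{eq:module-saving}
\int\|B_n(z)x\|_\theta\,dz\leq C|\ell|^{n(1/2-\eta_0)}\|x\|_\theta\qquad(x\in V_\theta).
\end{equation}

We now pass from $V_\theta$ back to $\C^\Aa$. For $a\in\Aa$ and $1\leq k<n$,
\[
M_n(z)\delta_a=\sum_{j\in[\ell^k]}z^j\,(\theta^k_j)_*\,M_{n-k}(z\pw{\ell^k})\delta_a .
\]
If $\theta^k_j\in\ker S_\theta$, then $(\theta^k_j)_*$ vanishes on $Z$, so $\|(\theta^k_j)_*x\|\leq C\|x\|_\theta$. The constant does not depend on $k$ or $j$, as the kernel is finite. By \eqref{eq:module-saving}, the sum of these terms has $L^1$ norm at most $C|\ell|^{k+n(1/2-\eta_0)}$.

Some column of some power of $\theta$ lies in the kernel, and the kernel is an ideal. So there is $\lambda<1$ such that at most $C\lambda^k|\ell|^k$ columns of $\theta^k$ lie outside it. The remaining terms therefore add up to a polynomial with at most $C\lambda^k|\ell|^n$ monomials, whose coefficients are unit vectors. By Parseval's identity its $L^1$ norm is at most $C\lambda^{k/2}|\ell|^{n/2}$. Choosing $k=\lfloor\eta_0n/2\rfloor$ for large $n$, we obtain \eqref{eq:saving} for some $\eta>0$.

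The bound on $\chi(\theta)$ follows by Jensen's inequality. Finally, \eqref{eq:saving} gives \eqref{eq:L1} for the constant sequence $\theta$, for every $k$ and every $\phi\in K=\C^\Aa$. Apply Lemma \ref{lem:carrier} to a basis of $K$ and to all $k$, and let $E$ be the union of the countably many carriers. Then $E$ has dimension at most $d-\eta/2$. The projection $\Pi(E)$ fixes every $U^p[\phi]_k$, so by Lemma \ref{lem:generate} it fixes all of $L^2(\mu)$.
\end{proof}

\begin{example}\label{ex:RS}
The Rudin--Shapiro substitution is
\[
1\mapsto12,\qquad2\mapsto13,\qquad3\mapsto42,\qquad4\mapsto43 .
\]
Every element of its semigroup has rank $2$. There are two minimal left ideals, given by the partitions $\{12\,|\,34\}$ and $\{13\,|\,24\}$, and each column acts on them as a constant map. The kernel module has coordinates
\[
s=x_1+x_2+x_3+x_4,\qquad u=x_1+x_2-x_3-x_4,\qquad v=x_1-x_2+x_3-x_4,
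\]
in which $\|x\|_\theta^2=\frac12|s|^2+\frac14(|u|^2+|v|^2)$. On the plane $s=0$ we have $B_1(z)(u,v)=(u+zv,\,u-zv)$, which is $\sqrt2$ times a unitary map. Every nonzero vector of this plane is flat for every $B_n$, and we recover the well-known Lebesgue component.
\end{example}

\section{Invertible corners and singular spectrum}\label{sec:corners}

We now show that long products of symbols with invertible corners cannot have flat vectors over every point. For a scalar polynomial $B$ of one variable the reason is simple: the extreme coefficient of $|B|^2$ is not zero. For matrices, the extreme coefficient of $\|B(z)x\|^2$ can vanish, and $x$ may depend on the fibre. We therefore study all possible $x$ at once, over the field of rational functions.

\subsection{Symbols in one variable}

\begin{prop}\label{prop:one}
Let $d=1$ and $q=\dim V$. Let $D_1,\dots,D_n$ be symbols on $V$, not necessarily normalised, whose first and last coefficients are invertible. If $n\geq q^4$, then $D_1*\cdots*D_n$ has a flat vector over only finitely many $w\in\T$.
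\end{prop}
\begin{proof}
Identify $V$ with $\C^q$. Let $\ell_k$ be the size of $D_k$, and put $N_k=\ell_1\cdots\ell_k$ and $F_k=D_1*\cdots*D_k$, with $N_0=1$ and $F_0=I$. For a matrix polynomial $F=\sum_j z^jP_j$ let $\widetilde F=\sum_j z^{-j}P_j^*$, so that $\widetilde F(z)=F(z)^*$ on $\T$. Write
\[
\widetilde F_kF_k=\sum_{|j|<N_k}z^jA_{k,j}.
\]
Let $\mathcal M$ be the space of $q\times q$ matrices over $\C(z)$. On $\mathcal M$ we define the $\C(z)$-linear forms
\[
t_k(X)=\tr(A_{k,0}X),\qquad e_{k,r}(X)=\tr\big((zA_{k,r}+A_{k,r-N_k})X\big)\quad(0<r<N_k).
\]
Let $W_k\subset\mathcal M$ be the common kernel of the forms $e_{k,r}$; thus $W_0=\mathcal M$. We shall prove that $t_n$ vanishes on $W_n$.

\emph{Step 1: passing from $W_k$ to $W_{k-1}$.} For $X\in\mathcal M$ put
\[
s_k(X)=\tr\big(F_k(z)X(z^{N_k})\widetilde F_k(z)\big).
\]
Grouping exponents modulo $N_k$ gives
\[
s_k(X)=t_k(X)(z^{N_k})+\sum_{0<r<N_k}z^{r-N_k}\,e_{k,r}(X)(z^{N_k}).
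\]
The functions $1$ and $z^{r-N_k}$ form a basis of $\C(z)$ over $\C(z^{N_k})$. So $X\in W_k$ if and only if $s_k(X)\in\C(z^{N_k})$, and in that case $s_k(X)=t_k(X)(z^{N_k})$.

Let $\Phi_k(X)=D_k(z)X(z^{\ell_k})\widetilde D_k(z)$. From $F_k(z)=F_{k-1}(z)D_k(z^{N_{k-1}})$ we get $s_{k-1}(\Phi_k(X))=s_k(X)$. Consequently, for $X\in W_k$,
\begin{equation}\label{eq:descent}
\Phi_k(X)\in W_{k-1}\qquad\text{and}\qquad t_{k-1}(\Phi_k(X))(z)=t_k(X)(z^{\ell_k}).
\end{equation}

\emph{Step 2: orders of vanishing.} Suppose that $t_n$ does not vanish on $W_n$. By \eqref{eq:descent}, $t_k$ does not vanish on $W_k$ for any $k\leq n$. Writing $\ord$ for the order at $z=0$, we may define
\[
m_k=\min\{\ord t_k(X):X\in W_k\text{ has no pole at }0\}.
\]
We claim that
\begin{equation}\label{eq:bounds}
1\leq\dim W_k\leq q^2\qquad\text{and}\qquad0\leq m_k\leq q^2-1 .
\end{equation}
Only the last inequality needs proof. The space $W_k\neq0$ is defined by a linear system of rank at most $q^2-1$, whose coefficients are polynomials of degree at most $1$. By Cramer's rule, $W_k$ is spanned by polynomial matrices of degree at most $q^2-1$. For one of these, $t_k(X)$ is a nonzero polynomial. Its degree, and hence its order, is at most $q^2-1$.

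\emph{Step 3: descent.} Call a basis of $W_k$ \emph{reduced} if its elements have no pole at $0$ and their values at $0$ are linearly independent over $\C$. Such a basis exists, because the rational functions without a pole at $0$ form a discrete valuation ring. An element of $W_k$ without a pole at $0$ has coordinates without a pole at $0$ in any reduced basis. So $m_k$ is the least order of $t_k$ on the elements of any reduced basis.

Let $k\geq1$, let $(X_i)$ be a reduced basis of $W_k$, and put $X_i'=z^{\ell_k-1}\Phi_k(X_i)$. These matrices lie in $W_{k-1}$ and have no pole at $0$. If $P$ and $P'$ are the first and last coefficients of $D_k$, then
\[
X_i'(0)=P\,X_i(0)\,(P')^*.
\]
As $P$ and $P'$ are invertible, these values are linearly independent. Hence the $X_i'$ are linearly independent over $\C(z)$, and $\dim W_k\leq\dim W_{k-1}$. If the two dimensions are equal, then $(X_i')$ is a reduced basis of $W_{k-1}$, and \eqref{eq:descent} gives
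\[
m_{k-1}=\ell_k-1+\ell_km_k>m_k .
\]
Thus the $n+1$ pairs $(\dim W_k,m_k)$, $0\leq k\leq n$, decrease strictly in the lexicographic order. By \eqref{eq:bounds} there are at most $q^4$ possible pairs. This contradicts $n\geq q^4$, so $t_n$ vanishes on $W_n$.

\emph{Step 4: flat vectors.} It follows that $t_n$ is a $\C(z)$-linear combination of the forms $e_{n,r}$. Clearing denominators, we find polynomials $p\neq0$ and $p_r$ with
\begin{equation}\label{eq:combination}
p(z)A_{n,0}=\sum_{0<r<N_n}p_r(z)\,(zA_{n,r}+A_{n,r-N_n}).
\end{equation}
Let $x$ be flat for $F_n$ over $w$. On $\Omega_{N_n}(w)$ we have
\[
\|F_n(z)x\|^2=x^*A_{n,0}x+\sum_{0<r<N_n}z^{r-N_n}\,x^*(wA_{n,r}+A_{n,r-N_n})x .
\]
The functions $1$ and $z^{r-N_n}$ are linearly independent on this fibre, so each coefficient in the sum vanishes. Evaluating \eqref{eq:combination} at $w$ gives $p(w)\,x^*A_{n,0}x=0$. Now $x^*A_{n,0}x$ is the sum of $\|Px\|^2$ over the coefficients $P$ of $F_n$. It is positive, because the first coefficient is invertible. Hence $w$ is a root of $p$.
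\end{proof}

\subsection{Block substitutions with invertible corners}

\begin{cor}\label{cor:corners}
Let $d\geq1$, let $u\neq v$ be two vertices of the cube $\{0,1\}^d$, and let $q=\dim V$. Let $D_1,\dots,D_n$ be symbols on $V$, each of which has invertible coefficients at the two corners corresponding to $u$ and $v$. If $n\geq q^4$, there is $w\in\T^d$ over which $D_1*\cdots*D_n$ has no flat vector.
\end{cor}
\begin{proof}
We may assume that $d\geq2$ and that $u$ and $v$ differ in their first coordinate. Write $z=(z_1,z')$, and regard each $D_k$ as a polynomial in $z_1$. Its first and last coefficients are matrix polynomials in $z'$, and each of them has an invertible coefficient at a corner of its own block. The determinant of such a matrix polynomial is not identically zero: after inverting some of the variables and multiplying by a monomial, its constant term is the determinant of that corner coefficient.

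Let $N_k=(N_{k,1},N_k')$ be the size of $F_k=D_1*\cdots*D_k$, with $N_0=(1,\dots,1)$. By the above, we can fix $z'\in\T^{d-1}$ so that, for every $k$, the one variable symbol
\[
z_1\mapsto D_k\big(z_1,(z')\pw{N'_{k-1}}\big)
\]
has invertible first and last coefficients. The product of these $n$ symbols is $z_1\mapsto F_n(z_1,z')$. By Proposition \ref{prop:one} it has no flat vector over some $w_1\in\T$. Put $w=(w_1,(z')\pw{N_n'})$. The fibre $\Omega_{N_n}(w)$ contains $\Omega_{N_{n,1}}(w_1)\times\{z'\}$, so $F_n$ has no flat vector over $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:corners}]
By Proposition \ref{prop:module}, the symbol $B_1$ on $V_\theta$ has invertible coefficients at two different corners. By Corollary \ref{cor:corners}, for $n=(\dim V_\theta)^4$ there is $w$ over which $B_n$ has no flat vector. So case (2) of Theorem \ref{thm:alternative} holds. A set of Hausdorff dimension less than $d$ has measure zero for $dz$, so the spectrum is purely singular.
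\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bijective}]
Every column permutes $\Lambda$, by Lemma \ref{lem:action}, so Theorem \ref{thm:corners} applies.
\end{proof}

\begin{example}\label{ex:quaternion}
Let $\Aa=\{\pm1,\pm\mathbf i,\pm\mathbf j,\pm\mathbf k\}$ be the quaternion group, and let $\theta$ be the substitution of length $4$ whose columns are the left multiplications by $1,\mathbf i,\mathbf j,\mathbf k$. It is bijective, and it is primitive because $\theta^2(a)$ contains every letter. Its columns do not commute. In the two dimensional irreducible representation, $1+\mathbf i+\mathbf j+\mathbf k$ has eigenvalues $1\pm\sqrt{-3}$, of modulus $\sqrt4$. So neither the commutative case nor the criterion of \cite{BS} applies. The spectrum is singular by Theorem \ref{thm:bijective}.
\end{example}

\begin{example}
Adding an identity column at each end of the substitution of Example \ref{ex:RS} gives the primitive substitution
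\[
1\mapsto1121,\qquad2\mapsto2132,\qquad3\mapsto3423,\qquad4\mapsto4434 .
\]
The kernel is unchanged, so there are still two minimal left ideals. The substitution matrix has the eigenvalue $2=\sqrt4$. But both end columns now fix each minimal left ideal, so the spectrum is singular by Theorem \ref{thm:corners}. Thus the kernel alone does not determine the spectral type.
\end{example}

\subsection{Sequences of substitutions and compact alphabets}
The number of factors needed in Corollary \ref{cor:corners} depends only on $q$. This makes our estimates uniform.

\begin{prop}\label{prop:uniform}
Given $q$, $L$ and $d$, there are $C$ and $\eta\in(0,\frac12]$ with the following property. Let $D_1,\dots,D_n$ be any symbols on $\C^q$ whose coefficients are all unitary and whose side lengths are at most $L$. If $F=D_1*\cdots*D_n$ has size $N$, then
\[
\int\|F(z)x\|\,dz\leq C|N|^{1/2-\eta}\|x\|\qquad(x\in\C^q).
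\]
\end{prop}
\begin{proof}
The symbols in question are normalised. They form a compact space $\mathcal U$, with one piece for each size. Put $m=q^4$. By Corollary \ref{cor:corners} and Lemma \ref{lem:kappa}(1), for each $(D_1,\dots,D_m)\in\mathcal U^m$ there is $w$ with
\[
\kappa(D_1*\cdots*D_m,w)<1 .
\]
By continuity the same holds on the product of a neighbourhood of this tuple with an open set $O\ni w$. Finitely many of the neighbourhoods cover $\mathcal U^m$; let $O_1,\dots,O_s$ be the corresponding open sets.

Choose $m'$ so large that every fibre $\Omega_{\ell'}(w)$ meets every $O_i$ whenever all sides of $\ell'$ are at least $2^{m'}$. By Lemma \ref{lem:kappa}(3), every product of $m+m'$ symbols from $\mathcal U$ has $\kappa<1$. By compactness, these values are bounded by some $\kappa_0\in(0,1)$. Lemma \ref{lem:kappa} now gives $\kappa(F)\leq\kappa_0^{\lfloor n/(m+m')\rfloor}$. Since $|N|\leq L^{dn}$, the result follows from Lemma \ref{lem:kappa}(2).
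\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sequences}]
Let $K\subset C(\Aa)$ be a nonzero finite dimensional space which is stable under $G$. The group acts on the dual space $V$ of $K$ by $(P_gx)(\phi)=x(\phi\circ g)$, and $P_{gh}=P_gP_h$. Choose an inner product on $V$ for which every $P_g$ is unitary. The evaluation maps $\mathrm{ev}_a\in V$, $a\in\Aa$, form a bounded set, and $P_g\mathrm{ev}_a=\mathrm{ev}_{g(a)}$.

Let $D_n$ be the symbol whose coefficients are the operators $P_g$ for the columns $g$ of $\theta^{(n)}$. For $\phi\in K$ we have
\[
\sum_jz^j\phi(\Theta^{k,n}_j(a))=\big((D_{k+1}*\cdots*D_n)(z)\,\mathrm{ev}_a\big)(\phi).
\]
By Proposition \ref{prop:uniform}, the estimate \eqref{eq:L1} holds with $\eta$ depending only on $\dim K$, $L$ and $d$. By Lemma \ref{lem:carrier}, the spectral measure of each $[\phi]_k$ is carried by a set of dimension at most $d-\eta/2$. In particular it is singular.

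By the Peter--Weyl theorem, the union of the spaces $K$ is dense in $C(\Aa)$. The vectors with singular spectral measure form a closed invariant subspace of $L^2(Y)$, so by Lemma \ref{lem:generate} they include all of $L^2(\mu)$. If $\Aa$ is finite, we take $K=\C^\Aa$. The union of countably many carriers then gives the dimension bound with $\delta=\eta/2$, as in the proof of Theorem \ref{thm:alternative}.
\end{proof}

The bound on the side lengths cannot be removed from Proposition \ref{prop:uniform}, even for $q=d=1$. By Kahane's theorem \cite{Kahane}, there are polynomials $D_k$ of sufficiently large sizes $\ell_k$, with coefficients of modulus one, such that $|D_k|\geq(1-4^{-k})\sqrt{\ell_k}$ on $\T$. All the products $F=D_1*\cdots*D_n$ then satisfy $|F|\geq\frac12|N|^{1/2}$.

\end{document}
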